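\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gg}{\mathcal{G}}\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Oo}{\mathcal{O}}\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Aa}{\mathcal{A}}\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Dd}{\mathcal{D}}\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Mm}{\mathcal{M}}\newcommand{\sG}{\mathsf{G}}
\newcommand{\hh}{\mathfrak{h}}\newcommand{\kk}{\Bbbk}
\newcommand{\HH}{\mathrm{H}}\newcommand{\pH}{{}^{\mathrm p}\mathrm{H}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Sat}{Sat}
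\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bimod}{Bimod}\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\MATM}{MATM}\DeclareMathOperator{\DATM}{DATM}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PU}{PU}

\begin{document}

\title{The integral and derived Satake equivalences for ramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the motivic Satake category with $\Z[\frac1p]$-coefficients for every very special parahoric over a nonarchimedean local field. It consists of bimodules over a Clifford algebra in the representation category of $\widehat G^I$. The Clifford algebra can be dropped except at the prime $2$ for one class of parahorics of odd unitary groups, where the equivalence stated in the literature fails. We then pass to derived categories. With rational coefficients we prove a monoidal derived equivalence for motives, allowing wild ramification. With $\Z_\ell$-coefficients we show that the algebra governing the derived category has cohomology $\Sym(\widehat{\mathfrak g}_I/\mathrm{torsion})$, also at bad primes, and that it is formal for $\ell\geq 3h-3$.
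\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

By the geometric Satake equivalence \cite{MV}, representations of the Langlands dual group can be realized as perverse sheaves on an affine Grassmannian. For a ramified group $G$ with a very special parahoric model $\Gg$, the dual group must be replaced by its inertia-invariants $H=\widehat G^I$. This is due to Zhu \cite{Zhu15} and Richarz \cite{Ric} for rational coefficients in equal characteristic. Integral coefficients are considered by Achar--Louren\c{c}o--Richarz--Riche \cite{ALRR2}, and by van den Hove \cite{vdH}, who works with motives and with local fields of either characteristic.

Let $k$ be the residue field, of characteristic $p$. Write $\Sat(\Lambda)=\MATM_{L^+\Gg}(\Gr_\Gg,\Lambda)$ for the equivariant mixed Artin--Tate motives, and $\Rep_H(\Lambda)$ for the representations of $H$ in $\MATM(\Spec k,\Lambda)$. Then \cite[Theorem 1.1]{vdH} asserts a monoidal equivalence
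\begin{equation}\label{old}
\Sat(\Lambda)\cong\Rep_H(\Lambda),\qquad \Lambda\in\{\Z[\tfrac1p],\ \Q,\ \F_\ell\ (\ell\neq p)\}.
\end{equation}
Our aim is to extend this to derived categories. But first it has to be corrected in one family of cases.

Take $p\ne2$ and $G$ a ramified $\PU_3$. It has two classes of special vertices. For each, the smallest Schubert variety of positive dimension is a surface, obtained by contracting a rational curve in a ruled surface. The curve has self-intersection $-1$ for one vertex and $-4$ for the other (Lemma \ref{vertices}). So the intersection cohomology with $\F_2$-coefficients has dimension $3$ in one case and $2$ in the other. Yet \eqref{old} would identify both with the same simple $H$-module. The example applies equally to the main theorem of the arXiv version of \cite{ALRR2}.

The simple factors of $G_{\ad,\breve F}$ with relative root system $BC_n$ are Weil restrictions of ramified groups $\PU_{2n+1}$. A special parahoric of such a factor has reductive quotient $\SO_{2n+1}$ or $\Sp_{2n}$. We call the factor \emph{orthogonal} or \emph{symplectic} for $\Gg$ accordingly. It contributes to $(\widehat G_{\ad})^I$ the factor
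\[\SO(V_n)=\{g\in\SL(V_n)\mid g\text{ preserves }b\},\]
where $V_n=\Z^{2n+1}$ and $b$ is the antidiagonal unimodular symmetric form. Let $\Cl$ be the tensor product, over the orthogonal factors, of the even Clifford algebras $\Cl^0(V_n)$, with $v^2=b(v,v)$. It is an algebra in $\Rep_H(\Lambda)$.

\begin{thm}\label{abelian}
Let $F$ be a nonarchimedean local field, or the completion of its maximal unramified extension. Let $\Gg$ be a very special parahoric model of a connected reductive $F$-group, and let $\Lambda$ be as in \eqref{old}.
\begin{enumerate}
\item There is a monoidal equivalence $\Sat(\Lambda)\cong\Bimod_{\Cl}(\Rep_H(\Lambda))$.
\item If $\Gg$ has no orthogonal factor, or if $2\in\Lambda^\times$, then \eqref{old} holds.
\item If $\Gg$ has an orthogonal factor, $p\neq2$ and $k=\bar k$, then $\Sat(\F_2)$ is not monoidally equivalent to the representation category of any affine group scheme. In particular, \eqref{old} fails for $\F_2$ and $\Z[\frac1p]$.
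\end{enumerate}
\end{thm}

Part (2) is the statement of \cite{vdH} in its correct range. The proof there treats both vertices alike, so we give a new one.

\subsection{Derived categories}

Let $N=\widehat{\mathfrak g}_I/\mathrm{torsion}$, where $\widehat{\mathfrak g}_I$ denotes the coinvariants of $\Lie\widehat G$. This is an $H$-stable lattice in $\hh=\Lie H_\Q$. Let ${}^cH=H_\Q\rtimes(\Gm\times\Gamma)$ be as in \cite[Corollary 9.6]{vdH}, so that $\Gm$ records the Tate twist. For an algebra $A$ in complexes of $H$-representations, $\Perf^H(A)$ denotes the thick subcategory of $A$-modules generated by the $V\otimes A$, with $V$ finitely generated.

\begin{thm}\label{rational}
For every $\Gg$ as above, the constructible Artin--Tate motives satisfy
\[\DATM^{\mathrm c}_{L^+\Gg}(\Gr_\Gg,\Q)\cong\Perf^{{}^cH}\big(\Sym(N_\Q(-1)[-2])\big)\]
as monoidal stable $\infty$-categories, compatibly with \eqref{old}.
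\end{thm}

\begin{thm}\label{derived}
Let $k=\bar k$ and $\ell\neq p$, with $\ell$ odd if $\Gg$ has an orthogonal factor. Let $\Lambda$ be $\Z_\ell$ or $\F_\ell$, and let $\Dd(\Lambda)$ be the $L^+\Gg$-equivariant constructible derived category of \'etale $\Lambda$-sheaves on $\Gr_\Gg$.
\begin{enumerate}
\item There is an algebra $A$ in $\Ind D^b(\Rep H_\Lambda)$ with
\[\Dd(\Lambda)\cong\Perf^H(A),\qquad \HH^*(A)\cong\Sym(N_\Lambda[-2]).\]
The equivalence is linear over $D^b(\Rep H_\Lambda)$, and the isomorphism is one of graded $H$-algebras.
\item Let $h$ be the largest Coxeter number of a simple factor of $H_\Q$, or $1$ if there is none. If $\ell\geq3h-3$, then $A$ is formal, so that $\Dd(\Lambda)\cong\Perf^H(\Sym(N_\Lambda[-2]))$.
\end{enumerate}
\end{thm}

The excluded case is reduced to this one in Remark \ref{remarks}. Part (1) gives a spectral sequence
\[\Ext^i_H(V,V'\otimes\Sym^jN)\Longrightarrow\Hom_{\Dd(\Lambda)}(V,V'[i+2j]),\]
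with no assumption that $\ell$ is good or prime to the ramification.

For split groups and coefficients of characteristic $0$, the derived equivalence is due to Bezrukavnikov--Finkelberg \cite{BF}, building on \cite{Gin,ABG}. Bando \cite{Ban} carried it to mixed characteristic. Chen \cite{Che} proved it for twisted groups over $\mathbb C(\!(t)\!)$ with complex coefficients. For tamely ramified groups, the Hecke categories in equal and mixed characteristic were compared by Yun--Zhu \cite{YZ2} and, for motives, by Bartling--\c{C}ilo\u{g}lu \cite{BC}. The absence of a derived motivic equivalence is noted in \cite{vdH2}. In positive characteristic, Riche \cite{Riche} treats split groups under restrictions on $\ell$, for the mixed category defined by parity sheaves. Unpublished work of Gaitsgory--Lurie on general coefficients is mentioned in \cite{Zhu09}. We know of no published proof of Theorem \ref{derived}(1) at bad primes, even for split groups.

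Theorem \ref{derived} falls short of a complete integral description in two respects. It does not describe convolution beyond the action of the heart, and for $\ell<3h-3$ it does not determine the higher structure of $A$.

\subsection{Outline and strategy of proof}

Section \ref{sec-rat} treats rational coefficients by equivariant cohomology. The method is that of \cite{Gin,BF,YZ1,Zhu17}, and the weight argument follows \cite{SW}. It needs neither fusion nor nearby cycles.

In Section \ref{sec-int} we decide when the resulting monoidal structure on the fiber functor is integral. We identify the dual group along the lines of \cite[\S VI.11]{FS}. The orthogonal vertex is then reached from the symplectic one by a Morita argument.

Section \ref{sec-der} contains the main new idea. The natural operations on perverse cohomology form a Hopf algebra, in analogy with the Steenrod algebra. The Iwahori--Whittaker category of \cite{BGMRR} bounds its top degree by $\dim\hh$. The rational theory supplies $\dim\hh$ primitive elements of degree one. As in Hopf's theorem, this forces an exterior algebra, and an Adams spectral sequence then computes $\HH^*(A)$.

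\subsection{Notation}

We keep the conventions of \cite{vdH}, and cite the numbering of its revised version. Geometric objects are perfect. We fix $S\subseteq T\subseteq B$, with $S$ a maximal $\breve F$-split torus. It splits over an unramified extension with group $\Gamma$. Roots and the Weyl group $W$ are those of $(G_{\breve F},S)$.

Put $X=X_*(T)_I$ and $T_H=\widehat T^I$. The $S$-fixed points of $\Gr=\Gr_\Gg$ are the $t^\nu$ with $\nu\in X$. Let $\sG$ be the reductive quotient of the special fiber of $\Gg$, and $d=\dim\sG=\dim\hh$. The unit for convolution is $\delta$, and $\mathcal J_!(\mu)$, $\mathcal J_*(\mu)$ are the standard and costandard objects. A \emph{lattice} is a representation on a finite free module.

\section{Rational coefficients}\label{sec-rat}

We first list what we use from the literature. We then construct the monoidal structure on the fiber functor and prove Theorem \ref{rational}.

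\subsection{Recollections}

The results (R1)--(R4) of \cite{vdH} are independent of the monoidal structure constructed in its \S7.2.
\begin{enumerate}
\item[(R1)] Convolution preserves Artin--Tate motives at all parahoric levels. On $\Gr$ it is t-exact up to Tor terms. The constant terms $\CT_P$ are t-exact and transitive. Total cohomology $\omega$ is exact and faithful, and is the sum of the weight functors $\CT_{B,\nu}$, placed in degrees $\langle2\rho,\nu\rangle$ \cite[\S\S5--6]{vdH}.
\item[(R2)] Over $\bar k$, the category $\Sat(\Q)$ is semisimple and the $\IC_\mu$ satisfy parity vanishing. The motive $\CT_{B,\nu}(\IC_\mu)$ is a sum of copies of $\Q(-\langle\rho,\mu+\nu\rangle)$. It is nonzero exactly when $\nu$ is a weight of the irreducible $H_\Q$-module of highest weight $\mu$ \cite[3.11, 6.18, 6.19]{vdH}.
\item[(R3)] For a closed finite union $Z$ of orbits, there is an object $P_Z$ such that $T_Z=\omega(P_Z)$ is a finite free graded algebra. The functor $P_Z\otimes_{T_Z}-$ identifies $T_Z$-modules in $\MATM(\Spec k)$ with the objects supported on $Z$. So $\Sat(\Z[\frac1p])$ is the category of comodules under the flat coalgebra $C=\varinjlim T_Z^\vee$ \cite[\S7.1]{vdH}.
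\item[(R4)] Over $\bar k$, an object of $\Sat$ for $G$ is an object of $\Sat$ for $G_\ad$ together with a refinement of its $\pi_1(G_\ad)_I$-grading to a $\pi_1(G)_I$-grading. The same holds on the dual side \cite[6.21 and the proof of 9.5]{vdH}.
\item[(R5)] The group $H$ is flat over $\Z$. Suppose $G_{\breve F}$ is adjoint and simple. Then $H$ is split semisimple and simply connected, except in type $BC_n$, where $H=\SO(V_n)$. Its fibers are connected. It has an open big cell, which is a product of $T_H$ and root subgroups. These are conjugate to simple root subgroups under integral Weyl representatives from the Levi subgroups of rank one. The group $\SO(V_n)$ is reductive over $\Z[\frac12]$. The root subgroups of $\SO(V_1)$ are $\{x^2=2y\}$, and its reduced fiber at $2$ is $\SL_2$ \cite{ALRR1}.
\end{enumerate}
The $\ell$-adic realizations are t-exact and jointly conservative \cite[2.9, 2.10]{vdH}. The analogues of (R1), (R3) and (R4) hold for $\Z_\ell$-sheaves, with coalgebra $C\otimes\Z_\ell$. As usual, constructible complexes on the Hecke stack are dualizable for convolution, and the dual of a flat perverse sheaf is flat perverse.

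\subsection{Equivariant cohomology}

We work over $\bar k$ with $\Q$-coefficients. Write $\Hom^*$ for the sum of the Hom-groups over all shifts and Tate twists, and define cohomology in the same way. For stratified Tate motives, $\Hom^*\otimes\Q_\ell$ is the graded Hom-group of the realizations. Indeed, by d\'evissage this reduces to the cohomology of cellular schemes and classifying stacks. So statements about $\Hom^*$ can be checked $\ell$-adically.

Let $R=\HH^*(BS)=\Sym X^*(S)_\Q$, with fraction field $K$. For a sum $\Ff$ of shifted and twisted intersection motives, put
\[\kappa_\sG(\Ff)=\HH^*_{L^+\Gg}(\Gr,\Ff),\qquad \kappa(\Ff)=\HH^*_S(\Gr,\Ff)=R\otimes_{R^W}\kappa_\sG(\Ff).\]
By parity these are free modules, with fiber $\omega(\Ff)$ at the origin. The localization theorem gives
\begin{equation}\label{loc}
\kappa(\Ff)\otimes_RK=\bigoplus_{\nu\in X}\HH^*_S(t^\nu,\Ff)\otimes_RK.
\end{equation}
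The two maps from the Hecke stack to $BL^+\Gg$ give two actions of $R^W$ on $\kappa_\sG(\Ff)$. They agree by \eqref{loc}, because $t^\nu$ centralizes $S$. By Leray--Hirsch, the cup product is then an isomorphism
\begin{equation}\label{kun}
\kappa_\sG(\Ff)\otimes_{R^W}\kappa_\sG(\Ff')\cong\kappa_\sG(\Ff\star\Ff').
\end{equation}
This makes $\kappa_\sG$, $\kappa$ and $\omega$ monoidal. Over $K$, it is the sum of the K\"unneth maps for the stalks at the points $(t^\nu,t^{\nu'})$, which convolution sends to $t^{\nu+\nu'}$.

\begin{lem}\label{ff}
The functor $\kappa$ identifies $R\otimes_{R^W}\Hom^*(\Ff,\Ff')$ with the $R$-linear maps $\kappa(\Ff)\to\kappa(\Ff')$ that respect \eqref{loc}.
\end{lem}
\begin{proof}
By duality and \eqref{kun}, we may assume $\Ff=\delta$ and $\Ff'=\IC_\mu$. The left side is then $S$-equivariant cohomology with support in $t^0$. Filtering by Iwahori orbits and using parity, we get an exact sequence of free $R$-modules
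\[0\to\HH^*_{S,\{t^0\}}(\Gr,\Ff')\to\kappa(\Ff')\to\HH^*_S(\Gr\setminus\{t^0\},\Ff')\to0.\]
So the first term is the intersection of $\kappa(\Ff')$ with the summand $\nu=0$ of \eqref{loc}.
\end{proof}

\begin{prop}\label{ratgroup}
The bialgebra $C_\Q$ is isomorphic to $\Oo(H_\Q)$. For each standard parabolic $P$ with Levi $M$, the functor $\CT_P$ is monoidal, compatibly with the fiber functors.
\end{prop}
\begin{proof}
The flip of the two factors in \eqref{kun} respects \eqref{loc}. By Lemma \ref{ff}, it comes from a commutativity constraint. Hence $\Spec C_\Q$ is an affine group scheme.

Filter $\kappa(\Ff)$ by the strata of the attractor for $P$, according to the value of $2\rho-2\rho_M$. Up to shifts, the associated graded module is $\kappa(\CT_P\Ff)$, which is free. So each step of the filtration is the intersection of $\kappa(\Ff)$ with a sum of terms of \eqref{loc}. It follows that \eqref{kun} is a filtered isomorphism. By Lemma \ref{ff} for $M$, its associated graded comes from an isomorphism
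\[\CT_P\Ff\star\CT_P\Ff'\cong\CT_P(\Ff\star\Ff').\]
These isomorphisms are associative, symmetric and transitive in $P$, since over $K$ they are the K\"unneth maps for stalks. For $P=B$, the induced filtration of $\omega$ is the one by degree. This gives the compatibility with fiber functors, and an embedding $T_H\subseteq\Spec C_\Q$.

By (R4), we may now take $G$ adjoint. The category is semisimple and finitely generated, and it has no nontrivial tensor subcategory with finitely many simple objects. So $\Spec C_\Q$ is connected reductive \cite[\S2]{DM}. The characters of the $\IC_\mu$ on $T_H$ are linearly independent, so $T_H$ is a maximal torus. The sets of weights of the irreducible representations determine the root datum. By (R2), they are the same as for $H_\Q$.
\end{proof}

Choose a closed embedding $\Gg\to\GL_n$ with quasi-affine quotient. Let $c$ be the equivariant Chern class of the pullback of the determinant line bundle, which is ample \cite{BS}. Its restriction to $t^\nu$ is
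\[\iota(\nu)=\pm\sum_\chi\langle\chi,\nu\rangle\chi,\]
where $\chi$ runs over the weights of $S$ in this representation. Thus $\iota\colon X_*(S)_\Q\to X^*(S)_\Q=\Lie T_{H,\Q}$ is a symmetric $W$-equivariant isomorphism. As $\iota$ is additive, $c$ is a derivation of the monoidal functor $\kappa_\sG$.

The reduction $e\in\hh$ of $c$ raises degrees by $2$, so it is a sum of simple root vectors. By ampleness, $e^{\langle2\rho,\mu\rangle}\neq0$ on $\omega(\IC_\mu)$. Taking $\mu$ regular, we see that all simple roots occur, so $e$ is regular nilpotent. We choose the isomorphism of Proposition \ref{ratgroup} so that $e$ corresponds to the pinning of $H$, up to a $\Gamma$-invariant rescaling fixed in Theorem \ref{group}. Since $c$ is defined over $k$ and has Tate twist $1$, this isomorphism is $\Gm\times\Gamma$-equivariant.

\subsection{Proof of Theorem \ref{rational}}

The tensor functor $\kappa_\sG$ defines an $H$-torsor on $\mathfrak c=\Spec R^W$. Together with $c$, it defines a map $\phi\colon\mathfrak c\to[\hh/H]$.

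Over $K$, the filtration for $B$ is split by \eqref{loc}. This trivializes the torsor, turns \eqref{loc} into the weight decomposition, and turns $c$ into the generic point of $\iota$. Hence the composite $\mathfrak c\to\hh/\!/H$ is an isomorphism. Moreover $\phi$ is $\Gm$-equivariant and $\phi(0)=e$, so $\phi$ lands in the regular locus $\hh_{\mathrm{reg}}$.

By Kostant's theorems \cite{Kos}, $[\hh_{\mathrm{reg}}/H]$ is the classifying stack of the flat $\mathfrak c$-group $\mathrm{Aut}(\phi)$, and $\hh\setminus\hh_{\mathrm{reg}}$ has codimension at least $2$. So $\Hom_H(V,V'\otimes\Oo(\hh))$ consists of the $\mathrm{Aut}(\phi)$-equivariant maps $\kappa_\sG V\to\kappa_\sG V'$. By flatness, equivariance can be tested over $K$, where the group is $T_H$.

Extend $\iota$ to an invariant form on $\hh$, and use it to identify $\hh^*$ with $N_\Q$. Then Lemma \ref{ff} gives
\begin{equation}\label{ext}
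\Hom^*(V,V')\cong\Hom_H\big(V,V'\otimes\Sym(N_\Q(-1)[-2])\big).
\end{equation}
This is compatible with composition, tensor products and $\Gamma$. Passing to associated graded modules shows that $\CT_B$ acts on \eqref{ext} through the projection
\begin{equation}\label{proj}
\pi\colon N_\Q\to X^*(S)_\Q
\end{equation}
onto the zero weight space.

Now let $k$ be arbitrary. Call a motive \emph{pure} if over $\bar k$ it is a finite sum of objects $\IC_\mu(n)[2n-\langle2\rho,\mu\rangle]$. By (R2), $\kappa_\sG$ of a pure motive lies in the bidegrees $(2n,n)$. Hence pure motives are stable under convolution. By Lemma \ref{ff}, they satisfy $\Hom(\Ff,\Ff'[i])=0$ for $i\neq0$. They also generate all constructible objects.

So the left side of the theorem is the category of bounded complexes of pure motives. This identification is monoidal, by the universal property of that category. By \eqref{ext} and its $\Gamma$-invariants, the corresponding shifted free modules on the right side form an equivalent monoidal additive category. They satisfy the same vanishing, and they generate. This proves the theorem.\qed

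\section{The integral equivalence}\label{sec-int}

In this section we prove Theorem \ref{abelian}. Let $\Lambda_0=\Z[\frac1{2p}]$ if $\Gg$ has an orthogonal factor, and $\Lambda_0=\Z[\frac1p]$ otherwise.

\subsection{Monoidality of the fiber functor}

\begin{prop}\label{monoidal}
The monoidal structure on $\omega$ is defined over $\Lambda_0$. Hence $\widetilde H=\Spec(C\otimes\Lambda_0)$ is a flat group scheme, and $\Sat(\Lambda_0)\cong\Rep_{\widetilde H}(\Lambda_0)$ monoidally.
\end{prop}
\begin{proof}
Both $\omega(\Ff\star\Ff')$ and $\omega\Ff\otimes\omega\Ff'$ are right exact and bilinear over $\MATM(\Spec k)$. By (R3), it suffices to show that the rational isomorphism is integral for $\Ff=\Ff'=P_Z$. Both sides are then constructible and torsion-free. So it is enough to treat flat perverse $\Z_\ell$-sheaves over $\bar k$, for each prime $\ell\notin\Lambda_0^\times$. By (R4) and the K\"unneth formula, we may take $G$ adjoint and simple.

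Let $R_\ell=\Sym_{\Z_\ell}X^*(S)$. On each component, $\omega$ of a flat perverse sheaf is free and of a single parity. Therefore $\kappa(\Ff)\otimes\kappa(\Ff')$ and $\kappa(\Ff\star\Ff')$ are finite free $R_\ell$-modules. They are identified over $R_\ell[\frac1\ell]$ by \eqref{kun}.

Suppose no root is divisible by $\ell$ in $X^*(S)$. The stabilizer of a point of $\Gr$ not fixed by $S$ lies in the kernel of a root. So the localization theorem holds over the local ring $(R_\ell)_{(\ell)}$. The K\"unneth maps for stalks are integral isomorphisms, so the two modules are also identified over $(R_\ell)_{(\ell)}$. As $R_\ell=R_\ell[\frac1\ell]\cap(R_\ell)_{(\ell)}$, they are identified over $R_\ell$.

The simple roots form a basis of $X^*(S)$. So the only remaining case is type $BC_n$ with $\ell=2$, and then $\sG=\Sp_{2n}$. Here $\HH^*(B\sG,\Z_2)=R_2^W$ is polynomial and $R_2$ is free over it. So the construction of \eqref{kun} works over $\Z_2$ without change.

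Finally, the antipode preserves $C$ because flat objects have flat duals.
\end{proof}

\subsection{Changing the special vertex}

Let $x$ be the vertex of $\Gg$, lying in a $\Gamma$-stable alcove. In each orthogonal factor, replace $x$ by the other special vertex of the alcove, and call the result $y$. Then $\Gg_y$ is very special and has no orthogonal factor. Let $n$ be the sum of the ranks $n_i$ of the orthogonal factors.

The quotients $Z_y$ and $Z_x$ of $L^+\Gg_y$ and $L^+\Gg_x$ by their intersection are products of Lagrangian and of maximal orthogonal Grassmannians, respectively. They have the same dimension. Let $\Sigma$ be the shifted constant perverse motive on the closed orbit $Z_y$ in $L^+\Gg_y\backslash LG/L^+\Gg_x$.

Convolution with $\Sigma$ is a pullback followed by a pushforward, both along smooth proper maps. So $\Sigma$ has a two-sided dual $\Sigma^\vee$, which is a shifted and twisted constant motive on $Z_x$. We get Frobenius algebras
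\[\Aa_y=\Sigma\star\Sigma^\vee,\qquad\Aa_x=\Sigma^\vee\star\Sigma.\]

\begin{lem}\label{vertices}
\begin{enumerate}
\item Convolution with $\Sigma$ or $\Sigma^\vee$, on either side, is t-exact. Rationally, $\Aa_y$ is the representation $\bigotimes_i\bigoplus_{m=0}^{n_i}\wedge^mV_{n_i}$.
\item Up to signs and powers of $p$, the composite of unit and counit $\delta\to\Aa_y\to\delta$ is $1$, and $\delta\to\Aa_x\to\delta$ is $4^n$.
\end{enumerate}
\end{lem}
\begin{proof}
We may treat one factor at a time, over $\bar k$.

(1) The dimensions of the convolution fibers and the rational multiplicities are determined by the Hecke algebra of the affine Weyl group. This is the same as for the split group $\mathrm{PSp}_{2n}$. There $x$ and $y$ are conjugate, convolution is semismall \cite[\S4]{MV}, and $\Sigma$ is the spin representation. The tensor square of that representation is $\bigoplus_{m=0}^n\wedge^mV_n$.

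(2) The first number is the self-intersection of the fiber over the base point in $Z_y\widetilde\times Z_x$. This fiber is a section over $Z_y$. Its normal bundle is the homogeneous bundle attached to the tangent space of $Z_x$. At the base point, the tangent weights are
\[\epsilon_i+\epsilon_j\ (i<j),\ 2\epsilon_i\quad\text{for }Z_y,\qquad-\epsilon_i-\epsilon_j\ (i<j),\ -\epsilon_i\quad\text{for }Z_x.\]
So the ratio of Euler classes is $\pm2^{-n}$ at each of the $2^n$ fixed points, and the localization formula gives $\pm1$. Exchanging $x$ and $y$ gives $\pm2^n\cdot2^n$. Perfection changes fundamental classes only by powers of $p$.
\end{proof}

\subsection{Identification of the dual group}

\begin{thm}\label{group}
There is a $\Gm\times\Gamma$-equivariant isomorphism $\widetilde H\cong H_{\Lambda_0}$.
\end{thm}
\begin{proof}
We first ignore $\Gamma$, and take $G$ adjoint and simple over $\breve F$.

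\emph{Rank one.} Here $G$ is a Weil restriction of $\PGL_2$ or $\PU_3$. Let $\mu$ generate the dominant cone, and put $V=\omega(\mathcal J_!(\mu))$. In the first case the Schubert variety is $\mathbb P^1$. In the second it is a surface, whose resolution has an exceptional curve of self-intersection a unit in $\Lambda_0$, by Lemma \ref{vertices}.

So $V/\ell$ is simple for all $\ell\notin\Lambda_0^\times$, of dimension $2$ or $3$. In particular $V\cong V^*$, and the invariant form on $V_\Q$ can be scaled to be unimodular. After rescaling a weight basis, we obtain a homomorphism $\widetilde H\to H$ that is generically an isomorphism. It suffices to show that it is schematically dominant modulo each $\ell$, because then $\Oo(H)\subseteq C$ is saturated.

Let $\bar H\subseteq H_{\F_\ell}$ be the image. It contains $T_H$. A representation of $\pi_0(\bar H)$ has only the weight $0$, so it is a sum of copies of $\delta$. Thus $\bar H$ is connected. It has no nontrivial character, since the weights of each object are stable under $\nu\mapsto-\nu$.

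If $\bar H_\red$ were solvable, it would have a nontrivial character. Composing with a high power of Frobenius would give one of $\bar H$. Hence $\bar H_\red=(H_{\F_\ell})_\red$, and we are done unless $H=\SO(V_1)$ and $\ell=2$.

In that case $V/2$ is not simple under the reduced group $\SL_2$, so $\bar H$ is not reduced. By (R5), $\Lie H_{\F_2}/\mathfrak{sl}_2$ is the simple two-dimensional $\SL_2$-module. So $\bar H$ contains the Frobenius kernel of $H_{\F_2}$. The equation $x^2=0$ shows that this kernel and $\SL_2$ generate $H_{\F_2}$.

\emph{Arbitrary rank.} Let $M$ be a standard Levi of semisimple rank one. It has an orthogonal factor only if $G$ does. By the first case, (R4) and Proposition \ref{ratgroup}, we get a homomorphism $\widehat M^I\to\widetilde H$. We rescale the components of $e$ by positive rational numbers to match the pinnings of these groups. This identifies $\widetilde H_\Q$ with $H_\Q$.

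Let $L$ be an $\widetilde H$-lattice. It is stable under each $\widehat M^I$, so by (R5) its matrix coefficients are integral on the big cell of $H$. The fibers of $H$ are connected group schemes, so the big cell is schematically dense in each of them. Hence the coefficients lie in $\Oo(H)$, and $C\subseteq\Oo(H)$.

For the reverse inclusion, it suffices to find such an $L$ for which $H\to\GL(L)$ is a closed immersion. If $H$ is simply connected semisimple, every generically faithful $L$ works, by the theorem of Prasad--Yu (\cite{PY}, \cite[Lemma VI.11.4]{FS}). If $H=\SO(V_n)$, then $V_n$ is simple modulo every prime, as we show in \S\ref{cliff}. So every $H$-lattice in $V_{n,\Q}$ is a multiple of $V_n$, and we take $L=V_n$.

The rescaling can be chosen constant on $\Gamma$-orbits. So the isomorphism is equivariant, as it was in Section \ref{sec-rat}.
\end{proof}

This proves Theorem \ref{abelian}(2). The cases $\Q$ and $\F_\ell$ follow by passing to the uniquely divisible objects and to the objects killed by $\ell$.

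\subsection{The Clifford algebra}\label{cliff}

\begin{proof}[Proof of Theorem \ref{abelian}(1)]
The counit $\Aa_x\to\delta$ is nonzero modulo each $\ell$, hence surjective. So the exact functor
\[\Theta(\Ff)=\Sigma\star\Ff\star\Sigma^\vee\]
from the Satake category at $x$ to the one at $y$ is conservative. It preserves colimits and has the left adjoint $\Sigma^\vee\star-\star\Sigma$. By Barr--Beck, it identifies $\Sat$ at $x$ with the $\Aa_y$-bimodules in $\Sat$ at $y$.

This equivalence is monoidal, because $\Sigma^\vee\otimes_{\Aa_y}\Sigma\to\delta$ is an isomorphism, as one sees after applying $\Sigma\star-$. By Theorem \ref{group} for $y$, it remains to show $\Aa_y\cong\Cl$.

Since $Z_y\widetilde\times Z_x$ is paved by affine spaces, $\Aa_y$ is given by a lattice. We treat one factor, and write $V=V_n$, with weight basis $v_{-n},\dots,v_n$. For $j\neq0$, the Lie algebra of $\SO(V)$ contains
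\[v\mapsto b(v,v_0)v_j-b(v,v_j)v_0.\]
On a monomial in $\wedge^mV$, this operator replaces $v_0$ by $\pm v_j$ if $v_0$ occurs, and otherwise replaces $v_{-j}$ by $\pm v_0$. So for $m\leq n$, any monomial generates $\wedge^mV$. This module is also self-dual, with highest weight space of rank one. Hence it is simple modulo every prime.

The standard and costandard objects of this highest weight therefore both equal $\wedge^mV$. So it splits off any lattice in which its highest weight is maximal. By Lemma \ref{vertices}(1) and descending induction on $m$,
\[\Aa_y=\bigoplus_{m=0}^n\wedge^mV.\]

Let $\varepsilon$ be the counit. The pairing $\varepsilon(aa')$ is unimodular, and the summands are orthogonal for it. Also $\varepsilon(1)$ is a unit, by Lemma \ref{vertices}(2). The nontrivial summand of $\Sym^2V_\Q$ does not occur in $\Aa_y$. So $v^2=\lambda\,b(v,v)$ for $v\in V\subseteq\Aa_y$, with $\lambda$ a scalar. Unimodularity on $V$ shows that $\lambda$ is a unit.

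We obtain an $H$-equivariant algebra map $\Cl^0(V)\to\Aa_y$, sending $vv'$ to $\lambda^{-1}vv'$. Rationally, the source is simple and both sides have dimension $4^n$, so the map is bijective. Up to a unit, $\varepsilon$ pulls back to the constant term on $\Cl^0(V)$. The pairing defined by the constant term is unimodular, as one sees in an orthogonal basis of $V$. So the map is an isomorphism.

It respects the grading and the $\Gamma$-action, because $\Cl_\Q$ has no nontrivial $H$-equivariant automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}(3)]
Work over $\F_2$. The Frobenius algebra $\Aa=\Aa_x$ has $\Hom(\delta,\Aa)=\Hom(\Aa,\delta)=\F_2$. By Lemma \ref{vertices}(2), its counit, multiplication and comultiplication satisfy
\begin{equation}\label{frob}
\varepsilon(1)=0,\qquad m\circ\Delta=\mathrm{id}.
\end{equation}
Suppose $\Sat(\F_2)$ is the representation category of a group scheme. Then $\Aa$ is an ordinary separable algebra. Its center is \'etale, so the group acts on it through a finite \'etale quotient. The tensor powers of the center thus have finitely many simple constituents.

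Now $\Aa$ is supported on the neutral component of $\Gr$. There, the powers of any $\IC_\mu$ with $\mu\neq0$ have infinitely many constituents. So the center is a sum of copies of $\delta$, and hence equals $\F_2$.

Therefore $\Aa$ is a matrix algebra, of size $r$ say. Its invariant functional $\varepsilon$ must be the trace. Then $\varepsilon(1)=r$ and $m\circ\Delta=r$, which contradicts \eqref{frob}.
\end{proof}

\begin{rmk}\label{remarks}
(1) The step of \cite{vdH} that fails is the monoidality of $\CT_B$ \cite[Corollary 7.8]{vdH}. For the orthogonal vertex of $\PU_3$, it would make $\CT_B(\Aa)$ a separable algebra of dimension $4$ with a nontrivial $\Z$-grading. Over $\bar\F_2$ this is the algebra of $2\times2$ matrices, and $\varepsilon=\tr(Q\,\cdot)$ for some invertible $Q$. Then \eqref{frob} says $\tr Q=0$ and $\tr Q^{-1}=1$. But $\tr Q^{-1}=\tr Q/\det Q$.

(2) The functor $\Theta$ is t-exact and conservative on unbounded derived categories of sheaves, it preserves colimits, and it detects constructibility. So Barr--Beck--Lurie identifies $\Dd(\Lambda)$ at $x$ with the modules over the monad $\Cl\star-\star\Cl$ on $\Dd(\Lambda)$ at $y$. Theorem \ref{derived} applies to $y$ for every $\ell\neq p$.
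\end{rmk}

\section{The derived category with integral coefficients}\label{sec-der}

We now prove Theorem \ref{derived}, keeping its hypotheses. By Theorem \ref{group}, the perverse heart of $\Dd(\Lambda)$ is $\Rep H_\Lambda$.

\subsection{The regular sheaf}

Lattices form a monoidal exact subcategory of the heart. Its derived category is $D^b(\Rep H_\Lambda)$, so the inclusion extends to a monoidal functor $D^b(\Rep H_\Lambda)\to\Dd(\Lambda)$, whose image generates.

After ind-completion, its right adjoint is continuous and conservative. By rigidity, it is also linear over representations. Let $A$ be the image of $\delta$ under this adjoint. Barr--Beck--Lurie gives $\Dd(\Lambda)\cong\Perf^H(A)$. If $\Rr$ is the ind-perverse sheaf corresponding to $\Oo(H)$, then
\[\HH^i(A)=\Hom(\delta,\Rr[i]).\]
Since $\Oo(H)$ is injective over a field, $\HH^0(A)=\Lambda$ and $\HH^1(A)=0$. By \eqref{ext}, $\HH^*(A_{\Z_\ell})[\frac1\ell]=\Sym(N_{\Q_\ell}[-2])$. Put $N'=\HH^2(A_{\Z_\ell})$.

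\begin{lem}\label{central}
The module $N'$ is an $H$-lattice in $N_{\Q_\ell}$, and $\pi(N')\subseteq X^*(S)\otimes\Z_\ell$. For $\xi\in N'$ and a lattice $U$, the maps $\xi\star1_U$ and $1_U\star\xi$ agree under the symmetry $\Rr\star U\cong U\star\Rr$.
\end{lem}
\begin{proof}
As $\HH^1(A_{\F_\ell})=0$, the module $N'$ is torsion-free. The map $\pi$ of \eqref{proj} is induced by $\CT_B$, so it is integral. This bounds the zero weight space of $N'$. Each root space injects into the zero weight space under the opposite root vector. So $N'$ is finitely generated.

The representation $\Rr\star U\star U^\vee$ is a direct sum of copies of $\Rr$. So $\Hom(U,\Rr\star U[2])$ is torsion-free, and the last assertion can be checked rationally. There it follows from \eqref{ext}.
\end{proof}

\subsection{Operations on perverse cohomology}

Let $\kk$ be a finite extension of $\F_\ell$ containing the $p$-th roots of unity. For $Y\in\Ind\Dd(\kk)$, put $\omega^*Y=\bigoplus_i\omega(\pH^iY)$. Convolution is t-exact. So $\omega^*$ is a monoidal functor from the homotopy category to graded vector spaces, with the Koszul sign rule.

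By Brown representability, there is an object $\Ee$ with
\[\Hom(Y,\Ee)=(\omega\,\pH^0Y)^*.\]
It lies in degrees $\geq0$, and $\pH^0\Ee=\Rr$. Testing on compact objects shows that $U\mapsto\Ee\otimes U$ is right adjoint to $\omega^*$.

Hence $\Bb=\omega^*\Ee$ is a graded bialgebra with $\Bb^0=\Oo(H_\kk)$. Each $\omega^*Y$ is a $\Bb$-comodule. Products of matrix coefficients of $Y$ and $Y'$ are matrix coefficients of $Y\star Y'$.

\begin{prop}\label{bound}
We have $\Bb^i=0$ for $i>d$.
\end{prop}
\begin{proof}
Take the vertex $x$ of $\Gg$ as origin of the apartment. Let $\Psi$ be the reduced root system whose affine hyperplanes are the walls. Let $z$ be the special vertex at which all simple roots of $\Psi$ equal $1$, and $\mathfrak a$ the alcove at $z$ on which they exceed $1$.

Let $J$ be the pro-unipotent radical of the Iwahori of $\mathfrak a$. Let $\chi$ be a generic character of the image of $J$ in the reductive quotient at $z$. Let $\Mm$ be the constructible derived category of sheaves on $\Gr$ equivariant for $J$ and the Artin--Schreier sheaf of $\chi$.

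The $J$-orbits are affine spaces, indexed by points $x+\nu$ of the apartment. The orbit of $x+\nu$ supports such a sheaf exactly when $\nu$ is antidominant. Its dimension is then $\sum_{a\in\Psi^+}a(z-\nu)$. So the orbit $O$ of $x$ has no other such orbit in its closure, and the perverse local system on $O$ has a clean extension $\mathcal W$.

Put $\Phi(Y)=\mathcal W\star Y$. By cleanness, $\Phi(Y)$ is both the $!$- and the $*$-pushforward along the affine morphism $O\widetilde\times\Gr\to\Gr$. So $\Phi$ is t-exact by Artin vanishing.

Let $J'=J\cap L^+\Gg$, and put $n=\dim J/J'$ and $m=\dim L^+\Gg/J'$. The right adjoint of $\Phi$ is $\Phi^R=\Av_*[n]$, where $\Av_*$ averages from $J'$ to $L^+\Gg$. Let $u$ be the dimension of the flag variety of $\sG$. The space $L^+\Gg/J'$ is affine over this flag variety. By Artin vanishing, $\Av_*$ therefore sends perverse sheaves to degrees $\leq m+u$.

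Counting affine roots $\psi$, we find
\[n=\#\{\psi(\mathfrak a)>0>\psi(x)\},\qquad m=\dim S+\#\{\psi(\mathfrak a)<0\leq\psi(x)\}=\dim S+u+n.\]
So $\Phi^R$ sends perverse sheaves to degrees $\leq m+u-n=d$.

We have $\Phi^R\Phi(Y)=\Phi^R(\mathcal W)\star Y$ and $\Phi^R(\mathcal W)\neq0$. Since $\omega^*$ is monoidal, $\Phi$ is faithful on the heart.

Since the orbits are affine spaces, $\Mm$ is the bounded derived category of its heart \cite[Corollary 3.3.2]{BGS}. Embed $\Phi(\Rr)$ into an injective ind-object $\mathcal I$ of that heart. Then
\[\Hom(Y,\Phi^R\mathcal I)=\Hom(\Phi\,\pH^0Y,\mathcal I)=\Hom(\pH^0Y,\pH^0\Phi^R\mathcal I).\]
The map $\Rr\to\pH^0\Phi^R\mathcal I$ is injective by faithfulness. It splits because $\Rr$ is injective. So $\Ee$ is a retract of $\Phi^R\mathcal I$, which lies in degrees $\leq d$.
\end{proof}

\begin{prop}\label{hopf}
The algebra $\Bb$ is graded commutative and equals $\wedge^*(N'_\kk)\otimes\Oo(H_\kk)$. The quotient $\Bb\otimes_{\Bb^0}\kk$ is the exterior Hopf algebra, with $N'_\kk$ primitive of degree $1$.
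\end{prop}
\begin{proof}
Apply Radford's theorem \cite{Rad} to the projection $\Bb\to\Bb^0$. It gives $\Bb=\bar\Bb\otimes\Bb^0$, where $\bar\Bb=\Hom(\delta,\pH^*\Ee)$ is a connected braided bialgebra. Its braiding is defined using the adjoint action of $\Bb^0$. The triangle $\Rr\to\Ee\to\tau^{\geq1}\Ee$ shows that
\[\bar\Bb^1=\Hom(\delta,\Rr[2])\supseteq N'_\kk.\]
Let $\xi_1,\dots,\xi_d$ be a basis of $N'$.

The element $\xi_j\in\bar\Bb^1$ is a matrix coefficient of the cone $Y_j$ of $\xi_j\colon\delta[-2]\to\Rr$. Let $U$ be a lattice. By Lemma \ref{central}, there is an isomorphism $Y_j\star U\cong U\star Y_j$ inducing the symmetry on cohomology. So $\xi_j$ commutes with the matrix coefficients of $U$, and hence with all of $\Bb^0$.

Thus the adjoint action on $\xi_j$ is trivial. The coproduct of $\bar\Bb$ therefore satisfies
\[\Delta(a\xi_j)=\Delta(a)(\xi_j\otimes1+1\otimes\xi_j)\]
with the ordinary sign rule. Choose functionals $f_i$ on $\bar\Bb^1$ with $f_i(\xi_j)=\delta_{ij}$, and set $\partial_i=(1\otimes f_i)\Delta$. Then
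\begin{equation}\label{der}
\partial_i(a\xi_j)=\delta_{ij}a-(\partial_ia)\xi_j.
\end{equation}

Suppose a homogeneous $a\neq0$ is killed by all $\partial_i$. Then $\partial_d\cdots\partial_1(a\xi_1\cdots\xi_d)=\pm a$. By Proposition \ref{bound}, $a$ has degree $0$. Applied to $\xi_i^2$ and $\xi_i\xi_j+\xi_j\xi_i$, this shows that these elements vanish. Taking $a=1$ shows that $\xi_1\cdots\xi_d\neq0$. So the $\xi_j$ generate an exterior algebra.

We claim that $a\xi_1\cdots\xi_r=0$ implies $a\in\sum_{j\leq r}\bar\Bb\xi_j$. Applying $\partial_r$ and using \eqref{der} gives
\[\big(a-(\partial_ra)\xi_r\big)\xi_1\cdots\xi_{r-1}=0,\]
so the claim follows by induction on $r$. By Proposition \ref{bound}, the claim applies with $r=d$ to every $a$ of positive degree. So the $\xi_j$ generate $\bar\Bb$.
\end{proof}

\begin{prop}\label{sym}
Multiplication induces an isomorphism $\Sym(N'_\Lambda[-2])\cong\HH^*(A_\Lambda)$.
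\end{prop}
\begin{proof}
We start over $\kk$. The comodule $\omega^*\Rr=\Oo(H)$ is coinduced along $\Bb\to\wedge^*N'_\kk$. So
\[\Ext^*_\Bb(\kk,\Oo(H))=\Sym N'_\kk\]
as algebras, with $\Sym^s$ in homological degree $s$ and internal degree $s$. The Koszul resolution of $\Oo(H)$ has terms $\Bb\otimes\Sym^sN'_\kk[-s]$.

By the universal property of $\Ee$, this resolution is realized by triangles
\[Y_s\to\Ee\otimes\Sym^sN'_\kk[-s]\to Y_{s+1},\qquad Y_0=\Rr,\]
with $Y_s$ in degrees $\geq s$. The resulting Adams spectral sequence converges to $\Hom(\delta,\Rr[*])$. Its term $\Sym^sN'_\kk$ contributes to degree $2s$, so it degenerates.

A product of $s$ classes in $N'_\kk$ is a composite of $s$ maps killed by $\omega^*$. It is detected by the Yoneda product of the corresponding classes in $\Ext^1_\Bb$ \cite{Moss}. Hence $\HH^*(A_\kk)$ is spanned by such products, and it has the Hilbert series of $\Sym(N'_\kk[-2])$. The same then holds over $\F_\ell$.

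In particular, $\HH^*(A_{\Z_\ell})\to\HH^*(A_{\F_\ell})$ is surjective, so $\HH^*(A_{\Z_\ell})$ is torsion-free. It is thus a subring of $\Sym N_{\Q_\ell}$ containing $\Sym N'$. This inclusion is bijective rationally and modulo $\ell$, so it is an equality.
\end{proof}

\subsection{Identification of the lattice}

The next result completes the proof of Theorem \ref{derived}(1).

\begin{prop}
We have $N'=N\otimes\Z_\ell$.
\end{prop}
\begin{proof}
\emph{The zero weight space.} That of $N$ is $X^*(T)_I/\mathrm{torsion}=X^*(S)$. So we must show that $\pi(N')=X^*(S)\otimes\Z_\ell$.

For a lattice $V$, the functor $\CT_B$ acts on $\Hom(V,\Rr[2])=V^*\otimes N'$ through $\pi$, as can be checked rationally. By Proposition \ref{sym}, the same holds modulo $\ell$. Every finite-dimensional representation over $\F_\ell$ is a quotient of a lattice and embeds into a sum of copies of $\Rr$. So for any $\xi\colon V\to V'[2]$ over $\F_\ell$, the matrix $\CT_B(\xi)$ has entries in the image of $\pi(N')$ in $\HH^2(BS,\F_\ell)$.

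Now let $\mu$ be regular dominant. The equivariant derived category of the orbit $\Gr_\mu$ is that of $BS$. For $\lambda\in\HH^2(BS,\F_\ell)$, take the complex on $BS$ with cohomology $\F_\ell$ in degrees $0$ and $1$ and Postnikov invariant $\lambda$. Let $Y$ be its extension by zero from $\Gr_\mu$, perversely normalized.

Then $\CT_{B,\mu}(Y)$ is the original complex. By t-exactness, $\CT_{B,\mu}$ sends the Postnikov invariant $\pH^1Y\to\pH^0Y[2]$ to $\lambda$. So $\pi(N')$ surjects onto $X^*(S)\otimes\F_\ell$, and we conclude by Nakayama's lemma.

\emph{The root spaces.} Let $i$ be the inclusion of $t^0$, and consider the spectral sequence
\[\HH^a(B\sG,\HH^b(i^!\Rr))\Rightarrow\HH^{a+b}(A).\]
Since $\HH^1(A)=0$, both $\HH^0(i^!\Rr)$ and $\HH^1(i^!\Rr)$ have only the weight $0$. So the root spaces of $N'$ are those of the non-equivariant costalk $\HH^2(i^!\Rr)$. These depend only on $G_\ad$, and so do the root spaces of $N$. The identification \eqref{ext} is compatible with $G\to G_\ad$, because it is normalized by \eqref{proj}.

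We may therefore replace $G$ by $(G_{\mathrm{sc}}\times T_{\mathrm{sc}})/Z(G_{\mathrm{sc}})$. For an absolute simple root $\beta$ of this group, the restriction $\beta|_S\in X^*(S)$ is primitive. So is the sum $\beta^\sharp\in X_*(S)$ of the coroots in the $I$-orbit of $\beta^\vee$.

Let $E,E'\in\Lie H$ be the sums of the positive and of the negative Chevalley generators of $\widehat{\mathfrak g}$ over this orbit. Let $v\in N$ be the class of one positive generator; it spans the corresponding root space. For $\lambda\in X^*(S)\subseteq N$ we have
\[E\lambda=-\langle\lambda,\beta^\sharp\rangle v,\qquad E'v=-\beta|_S.\]
By primitivity, any $H$-lattice with zero weight space $X^*(S)\otimes\Z_\ell$ has the root space $\Z_\ell v$. The other root spaces are conjugate to these under $W$.
\end{proof}

\subsection{Formality}

\begin{proof}[Proof of Theorem \ref{derived}(2)]
It suffices to treat $\Lambda=\Z_\ell$. We first claim that
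\begin{equation}\label{van}
\HH^{>0}(H,\wedge^iN^*\otimes\Sym^jN)=0\quad\text{for all }i,j.
\end{equation}
This is clear if $H$ is diagonalizable. Otherwise $\ell$ is odd, so $H$ is an extension of a diagonalizable group by a split semisimple one. It is enough to check the claim for the latter, modulo $\ell$.

The dominant weights $\lambda$ of $\wedge^*N$ are at most $2\rho_H$. So $\langle\lambda+\rho_H,\alpha^\vee\rangle\leq3(h-1)\leq\ell$ for all positive roots $\alpha$. Hence $N/\ell$ and the $\wedge^iN^*/\ell$ are sums of simple costandard modules \cite[II.5.6]{Jan}. In particular, $N/\ell$ is the coadjoint representation plus a trivial one. As $\ell$ is good, its symmetric powers have good filtrations \cite[II.4.22]{Jan}. Good filtrations are stable under tensor products \cite[II.4.21]{Jan}, which proves \eqref{van}.

We now descend formality from the generic fiber, in the spirit of \cite{Kal}. Let $\Omega$ be the cobar construction of the coalgebra $\bigoplus_i\wedge^iN[-i]$. It is quasi-isomorphic to $\Sym(N[-2])$. It is the union of subalgebras $\Omega_i$, where $\Omega_i$ is obtained from $\Omega_{i-1}$ by attaching the cells $\wedge^iN[-i-1]$.

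By \eqref{van}, the identity of $N=\HH^2(A)$ lifts to an algebra map $\Omega_1\to A$. The obstruction to extending a map $\Omega_{i-1}\to A$ over $\Omega_i$ lies in $\Hom(\wedge^iN,A[i+2])$. By \eqref{van}, this group is $\Hom_H(\wedge^iN,\HH^{i+2}A)$, which is torsion-free. So it is enough to show that the obstruction vanishes rationally.

By Theorem \ref{rational} and realization, $A[\frac1\ell]$ is formal. The map from $\Omega_{i-1}$ is then given by a twisting cochain $\tau$ of degree $1$ in
\[\Hom_H\Big(\bigoplus_j\wedge^jN[-j],\ \Sym(N_{\Q_\ell}[-2])\Big),\]
and the obstruction is a component of $\tau^2$. This convolution algebra is graded commutative, so $\tau^2=0$.

We obtain an algebra map $\Omega\to A$. It is an isomorphism on $\HH^2$, hence on all cohomology by part (1). Both sides are bounded below, so it is an equivalence.
\end{proof}

\begin{thebibliography}{BGMRR}

\bibitem[ABG]{ABG} S.~Arkhipov, R.~Bezrukavnikov, V.~Ginzburg, \emph{Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).

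\bibitem[ALRR1]{ALRR1} P.~Achar, J.~Louren\c{c}o, T.~Richarz, S.~Riche, \emph{Fixed points under pinning-preserving automorphisms of reductive group schemes}, arXiv:2212.10182.

\bibitem[ALRR2]{ALRR2} P.~Achar, J.~Louren\c{c}o, T.~Richarz, S.~Riche, \emph{A modular ramified geometric Satake equivalence}, arXiv:2403.10651.

\bibitem[Ban]{Ban} K.~Bando, \emph{Derived Satake category and affine Hecke category in mixed characteristics}, arXiv:2310.16244.

\bibitem[B\c{C}]{BC} S.~Bartling, R.~\c{C}ilo\u{g}lu, \emph{Parahoric motivic Hecke categories in equal and mixed characteristic}, arXiv:2609.05123.

\bibitem[BF]{BF} R.~Bezrukavnikov, M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[BGMRR]{BGMRR} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche, L.~Rider, \emph{An Iwahori--Whittaker model for the Satake category}, arXiv:1806.06527.

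\bibitem[BGS]{BGS} A.~Beilinson, V.~Ginzburg, W.~Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).

\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[Che]{Che} T.-H.~Chen, \emph{A relative Langlands dual realization of $T^*(G/K)$ and derived Satake}, arXiv:2601.18022.

\bibitem[DM]{DM} P.~Deligne, J.~Milne, \emph{Tannakian categories}, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[FS]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Gin]{Gin} V.~Ginzburg, \emph{Perverse sheaves on a loop group and Langlands' duality}, arXiv:alg-geom/9511007.

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Kal]{Kal} D.~Kaledin, \emph{Some remarks on formality in families}, Mosc. Math. J. 7 (2007).

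\bibitem[Kos]{Kos} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem[Mos]{Moss} R.~M.~F.~Moss, \emph{On the composition pairing of Adams spectral sequences}, Proc. London Math. Soc. 18 (1968).

\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[PY]{PY} G.~Prasad, J.-K.~Yu, \emph{On quasi-reductive group schemes}, J. Algebraic Geom. 15 (2006).

\bibitem[Rad]{Rad} D.~Radford, \emph{The structure of Hopf algebras with a projection}, J. Algebra 92 (1985).

\bibitem[Ric]{Ric} T.~Richarz, \emph{Affine Grassmannians and geometric Satake equivalences}, Int. Math. Res. Not. (2016).

\bibitem[Riche]{Riche} S.~Riche, \emph{Kostant section, universal centralizer, and a modular derived Satake equivalence}, arXiv:1411.3112.

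\bibitem[SW]{SW} W.~Soergel, M.~Wendt, \emph{Perverse motives and graded derived category $\mathcal O$}, J. Inst. Math. Jussieu 17 (2018).

\bibitem[vdH]{vdH} T.~van den Hove, \emph{The integral motivic Satake equivalence for ramified groups}, arXiv:2404.15694.

\bibitem[vdH2]{vdH2} T.~van den Hove, \emph{Cycles on splitting models of Shimura varieties}, arXiv:2603.08870.

\bibitem[YZ1]{YZ1} Z.~Yun, X.~Zhu, \emph{Integral homology of loop groups via Langlands dual groups}, Represent. Theory 15 (2011).

\bibitem[YZ2]{YZ2} Z.~Yun, X.~Zhu, \emph{Affine Hecke categories in equal and mixed characteristic}, arXiv:2511.10071.

\bibitem[Zhu09]{Zhu09} X.~Zhu, \emph{An example of the derived geometrical Satake correspondence over integers}, arXiv:0910.5702.

\bibitem[Zhu15]{Zhu15} X.~Zhu, \emph{The geometric Satake correspondence for ramified groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[Zhu17]{Zhu17} X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

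\end{thebibliography}

\end{document}
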